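\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\nnR}{\mathbb{R}_{\geq 0}}
\newcommand{\inner}[2]{\langle #1, #2\rangle}
\DeclareMathOperator{\vis}{vis}
\DeclareMathOperator{\hid}{hid}
\DeclareMathOperator{\OPT}{OPT}

\title{An Optimal Algorithm for Constrained Submodular Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The approximability of maximizing a non-negative submodular function over a matroid, or a DR-submodular function over a down-closed convex body, is a long-standing open problem. The $0.401$-approximation of Buchbinder and Feldman was recently improved by Aggarwal and Du to $2\sqrt3-3 = 0.46410\ldots$, while Aggarwal and Lu ruled out any ratio above $0.4705$. In this paper, we give matching upper and lower bounds. We define a constant $\alpha^*$ by a variational problem, and present a polynomial time $(\alpha^*-\eps)$-approximation algorithm for every constant $\eps>0$. We also show that $(\alpha^*+\eps)$-approximation requires exponentially many queries, even for a partition matroid. We do not determine the numerical value of $\alpha^*$, but we prove that $\alpha^*>0.46414$. Hence, our algorithm is strictly better than the best previous one, and $2\sqrt3-3$, which is a barrier for the previous method, is not the threshold of the problem.
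\end{abstract}

\section{Introduction}

Many problems in combinatorial optimization, including cut, coverage and facility location problems, ask for a feasible set maximizing a non-negative submodular function $f\colon 2^\cN\to\nnR$. The standard way to attack them is to maximize the multilinear extension $F$ of $f$ over a convex relaxation $P\subseteq[0,1]^\cN$, and then round the result. For a matroid~\cite{CCPV,CVZ10} or a constant number of knapsack constraints~\cite{KST}, the rounding is essentially free. The difficulty therefore lies in the fractional problem, which is usually studied for all DR-submodular functions $F$ and all solvable down-closed bodies $P$.\footnote{See Section~\ref{sec:prelim} for the definitions.}

Two special cases are fully understood. The best ratio is $1-1/e$ when $f$ is monotone~\cite{CCPV,NW}, and it is $1/2$ when there is no constraint~\cite{BFNS,FMV}. For the general case, a sequence of works obtained the ratios $0.325$~\cite{CVZ14}, $1/e$~\cite{FNS}, $0.372$~\cite{EN} and $0.385$~\cite{BF19}, followed by the $0.401$-approximation of Buchbinder and Feldman~\cite{BF24}. Very recently, Aggarwal and Lu~\cite{AL} obtained $4/9-\eps$, and Aggarwal and Du~\cite{AD} obtained $2\sqrt3-3-\eps$. Both works run an online linear optimization algorithm over $P$, and apply a fixed map to its iterates. Aggarwal and Du also showed that no single map gives a larger coefficient in this scheme.

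On the negative side, Oveis Gharan and Vondr\'ak~\cite{GV} used the symmetry gap technique~\cite{V} to prove an inapproximability of $0.478$. This was lowered to $8/17$ by Feldman and Kuhnle~\cite{FK} and, concurrently, to a constant $\beta_*\approx0.47044$ by Aggarwal and Lu~\cite{AL}.

\subsection{Our Contribution}

We show that the problem has a sharp threshold $\alpha^*$, given by Definition~\ref{def:template}. Our main result is an algorithm attaining it.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, there is a deterministic polynomial time algorithm that, given a non-negative differentiable DR-submodular function $F$ and a solvable down-closed convex body $P\subseteq[0,1]^\cN$, outputs $x\in P$ with $F(x)\geq(\alpha^*-\eps)\cdot\max_{y\in P}F(y)$.
\end{theorem}

\begin{corollary}\label{cor:discrete}
For every constant $\eps>0$, there is a randomized polynomial time $(\alpha^*-\eps)$-approximation algorithm for maximizing a non-negative submodular set function subject to a matroid constraint, or subject to a constant number of knapsack constraints.
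\end{corollary}

Both guarantees are optimal.

\begin{theorem}\label{thm:hard}
For every constant $\eps>0$, every (possibly randomized) $(\alpha^*+\eps)$-approximation algorithm for maximizing a non-negative submodular function subject to a partition matroid makes $2^{\Omega(|\cN|)}$ value queries. The same is true for maximizing a non-negative smooth DR-submodular function over a partition matroid polytope using value and gradient queries.
\end{theorem}

These theorems alone leave open the possibility that the algorithm of~\cite{AD} is already optimal. Our last theorem shows that it is not.

\begin{theorem}\label{thm:bound}
$\alpha^*>0.46414>2\sqrt3-3$.
\end{theorem}

By Theorem~\ref{thm:main} and the inapproximability result of~\cite{AL}, we also have $\alpha^*\leq\beta_*$. We stress two limitations. First, we do not know where $\alpha^*$ lies in $(0.46414,\beta_*]$, and the gain over $2\sqrt3-3$ that we can certify is small. Second, the algorithm of Theorem~\ref{thm:main} uses a finite table of rational numbers that depends only on $\eps$, and we prove the existence of this table by compactness. The running time is $C_\eps\cdot|\cN|^{O(1)}$, but we give no bound on $C_\eps$.

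\subsection{Techniques and Paper Structure}

The constant $\alpha^*$ is the worst gap of an object that we call a \emph{template} (Section~\ref{ssc:templates}). A template describes an instance in which the elements come in groups, the optimal solution takes a known fraction of each group, and the gradient gives no hint which fraction that is. Templates play the role of symmetry gap instances, but they are defined by linear conditions instead of a group action, which makes duality available. Our overall plan is analogous to Raghavendra's treatment of constraint satisfaction problems~\cite{R}, where one kind of gap instance governs both the algorithm and the hardness.

Section~\ref{sec:alg} presents the algorithm. We show that the inequality defining $\alpha^*$ has, up to an error of $\eps$, a finite dual certificate. Every point $x\in P$ partitions the elements according to their coordinates in $x$, and this defines a function that would be a template if it satisfied the linear conditions. The amount by which it violates each condition is bounded by a linear function of $o-x$, where $o$ is the optimal solution. Online linear optimization then makes the violations negligible on average. This last step is the reduction of Pedramfar and Aggarwal~\cite{PA}, which is also used in~\cite{AL,AD}. An obstacle is that the coordinates of $x$ can have unboundedly many scales. To keep the certificate finite, we allow templates to have one group of infinitesimal density, which absorbs all the small scales.

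Section~\ref{sec:bound} proves Theorem~\ref{thm:bound}, and builds heavily on~\cite{AL,AD}. From~\cite{AL} we take the map $x/(x+r)$ and the coordinate-by-coordinate comparison, which descends from Double-Greedy~\cite{BFNS}. From~\cite{AD} we take the exponential path for small coordinates, the averaging of two comparisons along this path, the bound on the second derivative along it, and the treatment of the face on which all large coordinates equal one.\footnote{This description refers to the version of~\cite{AD} that proves the ratio $0.4633$. The version proving $2\sqrt3-3$ may overlap further with Section~\ref{sec:bound}.} To pass $2\sqrt3-3$, we add a second candidate solution that discards almost all the large coordinates (two candidates were used in~\cite{AL} for cubic polynomials). We also add a step to the comparison that lets us profit from this candidate (Lemma~\ref{lem:outer}).

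Section~\ref{sec:hard} turns every template into a hard instance. After some surgery on the infinitesimal group, this is done with the smoothing idea of Vondr\'ak~\cite{V}.

\section{Preliminaries}\label{sec:prelim}

Inequalities between vectors are coordinate-wise. We write $\zero$ and $\one$ for the all zeros and all ones vectors, and $\one_e$ for a standard basis vector. A convex body $P\subseteq[0,1]^\cN$ is \emph{down-closed} if $\zero\leq x\leq y\in P$ implies $x\in P$, and it is \emph{solvable} if linear functions can be efficiently maximized over it.

A function $F$ on a box is \emph{DR-submodular} if $F(x+z\one_e)-F(x)\geq F(y+z\one_e)-F(y)$ whenever $x\leq y$, $z\geq0$ and all four points lie in the box. For differentiable functions this means that the gradient is non-increasing. If the gradient is locally Lipschitz, it means that all entries of the Hessian are non-positive almost everywhere. DR-submodularity is preserved by non-negative combinations, by limits, and by composition with affine maps having non-negative coefficients. As usual, algorithms may evaluate $F$ and $\nabla F$ anywhere in $[0,1]^\cN$. We use the following standard facts.

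\begin{lemma}\label{lem:basic}
Let $F\colon[0,1]^n\to\nnR$ be continuous and DR-submodular.
\begin{enumerate}
\item $F$ is concave along non-negative directions.\label{p:concave}
\item If $(1-\gamma)y\leq y'\leq y+\gamma(\one-y)$ for some $\gamma\in[0,1]$, then $F(y')\geq(1-\gamma)^2F(y)$.\label{p:near}
\item Fix an order of the coordinates, and define the \emph{greedy vector} $d$ by $d_i=F(\sum_{j\leq i}\one_j)-F(\sum_{j<i}\one_j)$. Then $F(y)\geq F(\zero)+\inner{d}{y}$ for every $y$. Moreover, if $y_1\geq\dots\geq y_n$, then $F(\zero)+\inner{d}{y}\geq(1-y_1)F(\zero)+y_nF(\one)$.\label{p:greedy}
\end{enumerate}
\end{lemma}
\begin{proof}
Property~\ref{p:concave} is well known (see Lemma~2.1 of~\cite{BF24}). Together with non-negativity, it gives $F(y\vee y')\geq(1-\gamma)F(y)$ and $F(y')\geq(1-\gamma)F(y\vee y')$, where $\vee$ is the coordinate-wise maximum. This proves Property~\ref{p:near}. For Property~\ref{p:greedy}, raise the coordinates from $0$ to $y_i$ in order. Step $i$ gains at least $y_id_i$ by DR-submodularity and concavity. The last claim follows by summation by parts.
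\end{proof}

Our algorithm uses the Online Frank-Wolfe algorithm as a procedure.

\begin{theorem}[Hazan and Kale~\cite{HK}]\label{thm:online}
There is a deterministic polynomial time algorithm that, given a solvable convex body $P\subseteq[0,1]^n$ and numbers $I$ and $B$, acts as follows. In each round $t=1,\dots,I$, it outputs $x_t\in P$ and then receives an arbitrary vector $v_t$ with $\|v_t\|_2\leq B$. For every $o\in P$, it guarantees $\sum_t\inner{v_t}{o-x_t}\leq O(B\sqrt n\cdot I^{3/4})$.
\end{theorem}

\subsection{Templates}\label{ssc:templates}

Consider $k$ groups of elements, and a hidden optimal solution that contains a $p_i$ fraction of group $i$. We describe a solution by the fraction $u_i$ that it takes of the optimal elements of group $i$, and the fraction $\ell_i$ that it takes of the other elements. In one additional group, the optimal elements are a vanishing minority. The solution takes an amount $a$ of these elements and an amount $s$ of the others, both measured relative to the number of optimal elements in this group. An algorithm that cannot recognize the optimal elements reaches only the \emph{diagonal} points $(q,q,0,s)$. For a function $G(u,\ell,a,s)$, we always write $g(q,s)=G(q,q,0,s)$.

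\begin{definition}\label{def:template}
A \emph{template} consists of a rational vector $p\in(0,1)^k$, for some $k\geq1$, and a continuously differentiable DR-submodular function $G\colon[0,1]^k\times[0,1]^k\times[0,1]\times[0,\infty)\to\nnR$ that is affine and non-decreasing in $a$, and obeys at every diagonal point
\begin{equation}\label{eq:calib}
\partial_{u_i}G=p_i\cdot\partial_ig\ ,\qquad\partial_{\ell_i}G=(1-p_i)\cdot\partial_ig\ ,\qquad\partial_aG\leq\partial_sg\ .
\end{equation}
Its \emph{hidden value} is $\hid(G)=G(\one,\zero,1,0)$, and its \emph{visible value} is $\vis(G)=\max_{q\leq p}g(q,1)$. We define $\alpha^*$ as the infimum of $\vis(G)/\hid(G)$ over all templates with $\hid(G)>0$.
\end{definition}

Note that $G$ is non-decreasing in $s$, since it is concave and non-negative on an infinite ray. We also need a version of the conditions that involves only values. A \emph{test} is a linear functional of $G$ having one of the following forms.
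\begin{align}
&G(q+\theta\one_i,q,0,s)-g(q,s)-p_i\cdot[g(q,s)-g(q-\theta\one_i,s)]\tag{T1}\\
&G(q,q+\theta\one_i,0,s)-g(q,s)-(1-p_i)\cdot[g(q,s)-g(q-\theta\one_i,s)]\tag{T2}\\
&G(q,q,1,s)-g(q,s)-\theta^{-1}\cdot[g(q,s)-g(q,s-\theta)]\tag{T3}\\
&G(\one,\one,0,s)-G(\one,\one,1,s)\tag{T4}
\end{align}
Here $q\in(0,1)^k$, $s>0$ and $\theta>0$ are rational, with $q\pm\theta\one_i\in(0,1)^k$ in (T1) and (T2), and $\theta<s$ in (T3). A function \emph{passes} a test if the value of the test is non-positive. By concavity, templates pass all tests. The next lemma is an approximate converse.

\begin{lemma}\label{lem:smooth}
Let $G$ be a non-negative continuous DR-submodular function on $(0,1)^{2k}\times[0,1]\times(0,\infty)$ that is affine and non-decreasing in $a$, and passes all tests of the forms (T1)--(T3). Let $\gamma\in(0,1)$ and $\beta=1-\gamma$. Let $\xi_0,\xi_1,\dots,\xi_k$ be independent random variables with smooth densities compactly supported in $(0,\gamma),(0,\gamma p_1),\dots,(0,\gamma p_k)$, and let $\xi=(\xi_1,\dots,\xi_k)$. Then
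\[
G_\gamma(u,\ell,a,s)=\mathbb E[G(\beta u+\xi,\beta\ell+\xi,\beta a,\beta s+\xi_0)]
\]
is a template with a locally Lipschitz gradient, and $\vis(G_\gamma)\leq\sup_{\zero<q<p}g(q,1)$. If $G$ is itself a template, then $\hid(G_\gamma)\geq\beta^2\hid(G)$.
\end{lemma}
\begin{proof}
Clearly, $G_\gamma$ is non-negative, DR-submodular, and affine and non-decreasing in $a$. Fix $a$. Moving in the direction $(\one,\one,0,1)$ amounts to shifting the densities, so the second derivative of $G_\gamma$ in this direction is locally bounded. This derivative is the sum of all the distributional second partial derivatives in the variables $(u,\ell,s)$, each of which is a non-positive measure. Thus, each of them is locally bounded. Since $G_\gamma$ is affine in $a$, its gradient is locally Lipschitz.

By continuity, $G$ passes the tests for irrational parameters too, and therefore so does $G_\gamma$. Letting $\theta\to0$ gives~\eqref{eq:calib} with ``$\leq$'' in all three conditions. The first two must be equalities since $\partial_{u_i}+\partial_{\ell_i}=\partial_i$ on the diagonal. The bound on $\vis(G_\gamma)$ holds since $g$ is non-decreasing in $s$, $\beta+\xi_0<1$, and $\zero<\beta q+\xi<p$ for $q\leq p$. The bound on $\hid(G_\gamma)$ follows from Property~\ref{p:near} of Lemma~\ref{lem:basic}.
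\end{proof}

\section{Our Algorithm}\label{sec:alg}

The table used by our algorithm comes from the next proposition. Let $\mathcal K(C,S)$ be the set of continuous DR-submodular functions $G$ on $[0,1]^{2k+1}\times[0,S]$ that are affine in $a$ and obey $0\leq G\leq C+s$. These functions need not pass any test.

\begin{proposition}\label{prop:cert}
For every rational $p\in(0,1)^k$ and $C,\eps>0$, there are a number $S\geq1$, a finite set $Q$ of rational vectors $q\leq p$, and finitely many tests $T$ (with $s\leq S$) having rational coefficients $c_T\geq0$, such that
\[
\alpha^*\cdot\hid(G)\leq\max_{q\in Q}g(q,1)+\sum_Tc_T\cdot T(G)+2\eps\qquad\forall\,G\in\mathcal K(C,S)\ .
\]
\end{proposition}
\begin{proof}
Enumerate the tests as $T_1,T_2,\dots$, and the rational vectors $\zero<q<p$ as $q^{(1)},q^{(2)},\dots$. Let $S_m\geq m$ be large enough for the first $m$ tests. We claim that, for some $m$, no $G\in\mathcal K(C,S_m)$ obeys
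\begin{equation}\label{eq:bad}
T_i(G)-1/m<0\quad\text{and}\quad g(q^{(i)},1)-\alpha^*\hid(G)+\eps<0\qquad\forall\,i\leq m\ .
\end{equation}
Otherwise, let $G_m$ obey~\eqref{eq:bad} for every $m$. These functions are concave in each variable and locally uniformly bounded. Hence, they are uniformly Lipschitz on compact subsets of $(0,1)^{2k}\times[0,1]\times(0,\infty)$. Pass to a subsequence along which $G_m\to G$ uniformly on such subsets and $\hid(G_m)\to H$. The limit $G$ passes the tests (T1)--(T3). It is non-decreasing in $a$ because $\partial_aG_m$ is non-increasing in all variables, and thus is bounded from below by the tests (T4). Additionally, $0\leq g(q,1)\leq\alpha^*H-\eps$ for all $\zero<q<p$. By Lemma~\ref{lem:smooth}, $G_\gamma$ is a template with $\vis(G_\gamma)\leq\alpha^*H-\eps$. Applying Property~\ref{p:near} of Lemma~\ref{lem:basic} to each $G_m$ gives $\hid(G_\gamma)\geq(1-\gamma)^2H$. For small $\gamma$, this contradicts the definition of $\alpha^*$.

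Fix $m$ as in the claim. As $G$ ranges over $\mathcal K(C,S_m)$, the $2m$ left hand sides in~\eqref{eq:bad} range over a convex set that misses the open negative orthant. Hence, there are non-negative multipliers $c_i$ and $\mu_i$, not all zero, such that
\[
\sum_ic_i[T_i(G)-1/m]+\sum_i\mu_i[g(q^{(i)},1)-\alpha^*\hid(G)+\eps]\geq0\qquad\forall\,G\in\mathcal K(C,S_m)\ .
\]
Plugging in $G=0$ shows that $\sum_i\mu_i>0$, so we may scale this sum to $1$. This gives the proposition with error $\eps$ and real coefficients. The tests are bounded on $\mathcal K(C,S_m)$, so the coefficients can be made rational at the cost of another $\eps$.
\end{proof}

\paragraph{Preprocessing.}
Let $n=|\cN|$, and assume that $1/\eps\geq4$ is an integer. We drop the coordinates that vanish on $P$, restrict every other coordinate $e$ to $[0,\max_{y\in P}y_e]$, and rescale it to $[0,1]$. Now $\one_e\in P$ for every $e$. The value $F_0=\max_eF(\one_e/2)$ is at most the optimum, and $F(y)\leq\sum_eF(y_e\one_e)\leq2nF_0$ on the entire cube. Next, we replace $F(y)$ with $F((1-2\eps)y+\frac\eps n\one)$. The inner map takes $P$ into $P$, and by Lemma~\ref{lem:basic} the optimum retains a $(1-2\eps)^2$ fraction of its value. By concavity and non-negativity, all partial derivatives are now at most $2n^2F_0/\eps$ in absolute value. Let $o\in P$ maximize the new function, and let $\OPT=F(o)$. We may assume that $\OPT>0$.

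\paragraph{Levels.}
Let $\beta=1-\eps$. We define $1/\eps$ \emph{levels} one after the other. Each has an integer parameter $k$, which is $1$ for the first level. Given $k$, let $p=(\beta,\beta^2,\dots,\beta^k)$ and $C=\beta^{-k}+1$, and take $S$, $Q$ and $c_T$ from Proposition~\ref{prop:cert}. Choose a rational $\tau\in(0,\beta^k)$ such that
\begin{equation}\label{eq:tau}
\tau S\leq\eps\qquad\text{and}\qquad\tau(C+S)\sum_Tc_T\leq\eps\ .
\end{equation}
The parameter $k'$ of the next level is any integer with $\beta^{k'}\leq\tau$. Thus, the intervals $(\tau,\beta^k)$ of the different levels are disjoint. All these values depend only on $\eps$.

Fix a level and a point $x\in P$. For $1\leq i\leq k$, let $\cN_i$ consist of the elements $e$ for which $i$ is the least positive integer with $p_i\leq x_e$. Let $\cN_0=\{e\mid x_e\leq\tau\}$. For $e\in\cN_i$ with $i\geq1$, set $o'_e=o_ep_i/x_e\in[\beta o_e,o_e]$. Define
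\[
y(u,\ell,a,s)_e=\begin{cases}o'_eu_i+(1-o'_e)\ell_i&\text{if }e\in\cN_i\text{ and }i\geq1\ ,\\\beta(ao_e+sx_e)&\text{if }e\in\cN_0\ ,\\0&\text{otherwise}\ ,\end{cases}
\]
and
\[
G^x(u,\ell,a,s)=(1-a)\cdot F(y(u,\ell,0,s))+a\cdot F(y(u,\ell,1,s))\ .
\]
By~\eqref{eq:tau}, these points lie in the cube for $s\leq S$. The points $y(q,q,0,s)$ do not depend on $o$, so the algorithm can compute them. Moreover, $y(q,q,0,1)\leq x$ for $q\leq p$, so these points belong to $P$.

\begin{lemma}\label{lem:tests}
We have $G^x/\OPT\in\mathcal K(C,S)$. Additionally, for every test $T$ of the level, one can efficiently compute, without knowing $o$, a vector $v_T$ with $\|v_T\|_\infty\leq2n^2F_0/\eps$ such that
\[
T(G^x)\leq\inner{v_T}{o-x}+\tau(C+S)\cdot\OPT\ .
\]
\end{lemma}
\begin{proof}
The map $y$ is affine with non-negative coefficients, so $G^x$ is DR-submodular. Since $y\leq(\beta^{-k}+s)x+o$, the point $y/(C+s)$ belongs to $P$. Concavity along the ray from $\zero$ now gives $F(y)\leq(C+s)\OPT$.

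Consider a test of one of the first three forms, and let $d=\nabla F(y(q,q,0,s))$. By concavity, the value of (T1) is at most
\[
\theta\sum_{e\in\cN_i}d_e(o'_e-p_i)=\theta\sum_{e\in\cN_i}d_e\frac{p_i}{x_e}(o_e-x_e)\ .
\]
Similarly, the value of (T2) is at most the negation of this expression, and the value of (T3) is at most $\beta\sum_{e\in\cN_0}d_e(o_e-x_e)$.

For (T4), let $\bar y=y(\one,\one,0,s)$. Let $d$ be the greedy vector of the function $y'\mapsto F(\bar y+\beta y')$ on $[0,1]^{\cN_0}$, with the elements ordered by non-increasing $x_e$, and pad it with zeros. By Lemma~\ref{lem:basic}, the value of the test is at most $-\inner{d}{o}$, and $\inner{d}{x}\geq-\tau F(\bar y)\geq-\tau(C+S)\OPT$. Thus, we can take $v_T=-d$.
\end{proof}

\begin{algorithm}
\DontPrintSemicolon
\caption{\texttt{Main Algorithm}$(F,P,\eps)$}\label{alg:main}
Preprocess the instance, and start the algorithm of Theorem~\ref{thm:online} on $P$.\\
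\For{$t=1$ \KwTo $I$}{
Get the point $x_t$ from the online algorithm.\\
\lForEach{level}{record the candidates $y(q,q,0,1)$ of $x_t$ for all $q\in Q$.}
Give the online algorithm the average $v_t$, over the levels, of $\sum_Tc_Tv_T$.
}
\Return the candidate maximizing $F$, mapped back to the original instance.
\end{algorithm}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\mathrm{ALG}$ be the value of the output of Algorithm~\ref{alg:main}. By Proposition~\ref{prop:cert}, Lemma~\ref{lem:tests} and~\eqref{eq:tau}, in every round and for every level,
\begin{equation}\label{eq:round}
\alpha^*\cdot\hid(G^{x_t})\leq\mathrm{ALG}+\Big\langle\sum_Tc_Tv_T,\,o-x_t\Big\rangle+3\eps\cdot\OPT\ .
\end{equation}

Let $\phi(z)=F((z_eo_e)_{e\in\cN})$. For each level, $\hid(G^{x_t})=\phi(z)$ for a vector $z\in[0,1]^\cN$ that has $z_e\geq\beta$ unless $(x_t)_e\in(\tau,\beta^k)$. These intervals are disjoint, so the average $\bar z$ of the vectors $z$ over the levels is at least $\beta^2\one$. Let $d$ be the greedy vector of $\phi$ for the order of non-increasing $\bar z_e$. By Lemma~\ref{lem:basic}, the average of $\hid(G^{x_t})$ over the levels is at least $\phi(\zero)+\inner{d}{\bar z}\geq\beta^2\OPT$. Averaging~\eqref{eq:round} over the levels and rounds now gives
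\[
\mathrm{ALG}\geq(\alpha^*\beta^2-3\eps)\cdot\OPT-\frac1I\sum_{t=1}^I\inner{v_t}{o-x_t}\ .
\]
We have $\|v_t\|_2=O_\eps(n^{2.5}F_0)$ and $F_0=O(\OPT)$. By Theorem~\ref{thm:online}, some $I=O_\eps(n^{12})$ makes the subtracted term at most $\eps\cdot\OPT$. Rescaling $\eps$ completes the proof.

\begin{proof}[Proof of Corollary~\ref{cor:discrete}]
Drop the elements that are infeasible on their own, and run Algorithm~\ref{alg:main} on the multilinear extension. Every value of $f$ is now at most $n$ times the optimum. Hence, sampling estimates the vectors $v_t$ and the values of the candidates, with high probability, up to any inverse polynomial fraction of the optimum. Theorem~\ref{thm:online} applies to the estimated vectors, so the analysis loses only another $\eps$. The corollary follows from the rounding of~\cite{CCPV,CVZ10} for a matroid, and from the reduction of~\cite{KST} for knapsack constraints.
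\end{proof}

\section{A New Bound for Templates}\label{sec:bound}

In this section, we prove Theorem~\ref{thm:bound}. Fix a template $(p,G)$. By Lemma~\ref{lem:smooth}, we may assume that its gradient is locally Lipschitz. Let $\Gamma(r)=1+r+\frac1{4r}$, and set
\begin{gather*}
\rho=0.8575\ ,\qquad\sigma=1-\rho\ ,\qquad\kappa=0.005\ ,\qquad r_0=\frac47\ ,\qquad r_1=\frac{\rho+\kappa}{1-\kappa}\ ,\\
\omega=\frac{1-\kappa}{4r_1}\approx0.286964\ ,\qquad\eta_0=\frac\omega{1+\rho}\approx0.154489\ ,\\
\mu_0=\kappa\Gamma(r_0)\approx0.010045\ ,\qquad\mu_1=(1-\kappa)\Gamma(r_1)=1+\rho+\omega\approx2.144464\ .
\end{gather*}
These values are chosen so that
\begin{equation}\label{eq:key}
\mu_0+\rho(1+\eta_0)=1.000019\ldots\geq1\qquad\text{and}\qquad\frac1{\mu_0+\mu_1}>0.464142\ .
\end{equation}

We call an index $i$ \emph{small} if $p_i\leq\sigma$, \emph{middle} if $p_i(1-p_i)>\rho\omega$, and \emph{outer} otherwise. Middle indices have $0.437<p_i<0.563$. We use two candidate solutions $h^1$ and $h^0$, whose coordinates are as follows.
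\[
\begin{array}{c|ccc}
&\text{small}&\text{outer}&\text{middle}\\\hline
h^1_i&1-e^{-p_i}&p_i/(p_i+\rho)&(p_i+\frac1{4r_1})/\Gamma(r_1)\\[1mm]
h^0_i&1-e^{-p_i}&0&(p_i+\frac1{4r_0})/\Gamma(r_0)
\end{array}
\]
Both vectors are at most $p$. For outer indices this holds since $p_i+\rho>1$, and for middle indices it holds since $p_i>49/113\geq1/(1+4r^2)$ for $r\in\{r_0,r_1\}$. Given~\eqref{eq:key}, Theorem~\ref{thm:bound} therefore follows from the next proposition.

\begin{proposition}\label{prop:two}
$\hid(G)\leq\mu_1\cdot g(h^1,1)+\mu_0\cdot g(h^0,1)$.
\end{proposition}

The proof uses the following additional constants, where $\bar r=\rho+\kappa(1+r_0)\approx0.865357$.
\begin{gather*}
c=\frac{36-19\bar r}{17}\approx1.150483\ ,\qquad\zeta=\frac{19\rho}{17c}\approx0.833026\ ,\qquad\delta=\frac{17\mu_0+19\kappa/(4r_0)}{17c}\approx0.010856\ ,\\
\chi=\frac{\mu_1}c-1\approx0.863968\ ,\qquad\nu=c(\chi+\zeta\eta_0+\delta)\approx1.154530\ .
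\end{gather*}

\subsection{Small Indices}

For a time $t\in[0,1]$ and a small index $j$, let $b_j=b_j(t)=1-e^{-tp_j}$. In the rest of this section, a \emph{point} $v$ assigns a pair $(u_i,\ell_i)$ to every index that is not small. A \emph{vector} $q$ assigns a single number to every such index, and is identified with the point $(q,q)$. Let $o$ be the point $(\one,\zero)$. We define two functions of $v$.
\begin{itemize}
\item $A_t(v)$ is the value of $G$ at $v$ when $a=0$, $s=t$ and $(u_j,\ell_j)=(b_j,b_j)$ for all small $j$.
\item $B_t(v)$ is the value of $G$ at $v$ when $a=1$, $s=t$ and $(u_j,\ell_j)=(1,b_j)$ for all small $j$.
\end{itemize}
Let $D_t=B_t-A_t$, $E(t)=A_t(\one)$ and $\hat E(t)=B_t(\one)$. A dot denotes a derivative with respect to $t$.

\begin{lemma}\label{lem:small}
For every vector $q$, the following hold.
\begin{enumerate}
\item $D_t$ is non-increasing, $\dot A_t(q)$ is non-increasing in $q$, and $D_t(q)\leq\dot A_t(q)$.\label{s:first}
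\item $\dot E\geq-\sigma E$, and $\ddot A_t(q)\leq\sigma^2E(t)$ for almost every $t$.\label{s:second}
\item $\hid(G)\leq B_t(o)+\hat E(0)-\hat E(t)$.\label{s:hid}
\item $\hat E(t)\geq e^{-\sigma t}\hat E(0)$ and $\hat E(t)\geq(1-\sigma)E(t)$.\label{s:top}
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\dot A_t(q)=\sum_jp_j(1-b_j)\partial_jg+\partial_sg$, where the sum is over the small indices. The monotonicity claims follow from DR-submodularity. By concavity and~\eqref{eq:calib}, $D_t(q)\leq\sum_j(1-b_j)\partial_{u_j}G+\partial_aG\leq\dot A_t(q)$.

If $0\leq\theta_j\leq\theta$, then concavity and non-negativity give $\sum_j\theta_j(1-b_j)\partial_jg\geq-\theta E(t)$ at $q=\one$. Taking $\theta_j=p_j$, and using $\partial_sg\geq0$, we get $\dot E\geq-\sigma E$. The partial derivatives of $g$ are non-increasing in $t$, so $\ddot A_t(q)\leq-\sum_jp_j^2(1-b_j)\partial_jg$. The right hand side is largest at $q=\one$, where it is at most $\sigma^2E(t)$.

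Part~\ref{s:hid} holds since $\hid(G)=B_0(o)$ and $B_t(o)-B_0(o)\geq B_t(\one)-B_0(\one)$.

The first inequality of Part~\ref{s:top} follows from concavity, non-negativity and monotonicity in $s$, since $b_j\leq1-e^{-\sigma t}$. For the second, start from the point defining $E(t)$, and raise the coordinates $u_j$ from $b_j$ to $1$ in the order of non-increasing $p_j$. Let $g_j$ be the value that we would get by raising both $u$ and $\ell$ to $1$ for the first $j$ indices in this order. By DR-submodularity and~\eqref{eq:calib}, step $j$ gains at least $p_j(g_j-g_{j-1})$. By summation by parts, the total gain is at least $-\sigma g_0=-\sigma E(t)$. Finally, raising $a$ to $1$ does not decrease the value.
\end{proof}

\subsection{Middle and Outer Indices}

We now fix $t$ and omit it from the notation. Throughout, $\Phi$ is either $A$ or $B$. We set $\iota=0$ in the first case and $\iota=1$ in the second, so that $\Phi=A+\iota D$. The next lemma bounds the loss from making a single index $i$ diagonal. The values of this index are written after a semicolon.

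\begin{lemma}\label{lem:step}
Let $h\in(0,1)$ and $\eta\in[0,h]$. Let $v$ be a point and $q^-,q^+$ be vectors, over the indices other than $i$, such that $q^-\leq v\leq q^+$. Denote $\Delta^-=A(q^-;h)-A(q^-;0)$ and $\Delta^+=A(q^+;h)-A(q^+;1)$. Then
\[
\Phi(v;1,\eta)-\Phi(v;h,h)\leq\frac{p_i(1-h)}h\Delta^-+\frac{(1-p_i)(h-\eta)}{1-h}\Delta^++\iota\,\frac{h-\eta}{1-h}[D(q^+;h)-D(q^+;1)]\ .
\]
\end{lemma}
\begin{proof}
Follow the path $u_i=1-\theta(1-h)$, $\ell_i=\eta+\theta(h-\eta)$ for $\theta\in[0,1]$. Along it, $\Phi$ decreases at the rate $(1-h)\partial_{u_i}\Phi-(h-\eta)\partial_{\ell_i}\Phi$. The current point lies between the vectors $(q^-;\theta h)$ and $(q^+;u_i)$. Since the partial derivatives of $D$ are non-positive, \eqref{eq:calib} gives
\[
\partial_{u_i}\Phi\leq p_i\,\partial_iA(q^-;\theta h)\qquad\text{and}\qquad\partial_{\ell_i}\Phi\geq(1-p_i)\,\partial_iA(q^+;u_i)+\iota\,\partial_iD(q^+;u_i)\ ,
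\]
where $\partial_i=\partial_{u_i}+\partial_{\ell_i}$. The lemma follows by integrating over $\theta$.
\end{proof}

Below, a pair such as $(q,o)$ lists the outer indices first and the middle indices second.

\begin{lemma}\label{lem:middle}
Let $q$ be a vector over the outer indices, and let $h_i=(p_i+\frac1{4r})/\Gamma(r)$ for the middle indices. If $r=r_1$, or if $r=r_0$ and $\Phi=A$, then
\[
\Phi(q,o)\leq\Gamma(r)A(q,h)-rA(q,\zero)-\frac1{4r}A(q,\one)+\iota\,[(1+\chi)D(q,h)-\chi D(q,\one)]\ .
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:step} with $\eta=0$ to the middle indices one after the other. The vectors $q^-$ and $q^+$ equal $q$ on the outer indices and $h$ on the middle indices already processed. On the remaining indices they equal $0$ and $1$, respectively. We have
\[
rh_i-p_i(1-h_i)=\frac{1-h_i}{4r}-(1-p_i)h_i=\frac{(p_i-1/2)^2}{\Gamma(r)}\geq0\ ,
\]
and $\Delta^-/h_i+\Delta^+/(1-h_i)\geq0$ by DR-submodularity. Hence, the first two terms in Lemma~\ref{lem:step} add up to at most $r\Delta^-+\frac1{4r}\Delta^+$. For $r=r_1$ we have $h_i<0.4$, so $h_i/(1-h_i)\leq\chi$, and the difference of $D$ values multiplying this coefficient is non-negative. The resulting bounds telescope.
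\end{proof}

For an outer index $i$, let $h_i=h^1_i$ and
\[
\omega_i=\frac{p_i(1-p_i)}\rho\ ,\qquad\eta_i=\frac{\omega-\omega_i}{p_i+\rho}\ ,\qquad\eta'_i=\min\{\eta_i,\ \zeta\eta_i+\delta\}\ .
\]

\begin{lemma}\label{lem:numbers}
Every outer index obeys $0\leq\eta_i\leq\eta_0$, $\eta'_i\leq h_i$ and $(h_i-\eta'_i)/(1-h_i)\leq\chi$.
\end{lemma}
\begin{proof}
The definition of outer indices gives $\eta_i\geq0$. As a function of $p_i\in[\sigma,1]$, $\eta_i$ is convex, and its values at the endpoints are $\omega-\sigma<\eta_0$ and $\eta_0$. Hence, $\eta_i\leq\eta_0$ and $\eta'_i\leq\zeta\eta_0+\delta<0.14<\sigma\leq h_i$.

The last claim is equivalent to $(1-\eta'_i)(p_i+\rho)\leq\rho(1+\chi)\approx1.598$. If $\eta'_i=\eta_i$, then the left hand side is $p_i+\omega_i+\rho-\omega\leq\frac{(1+\rho)^2}{4\rho}+\rho-\omega<1.58$. Otherwise, it is $(1-\delta)(p_i+\rho)-\zeta(\omega-\omega_i)$. This expression increases with $p_i$ because $1-\delta>\zeta/\rho$, so it is at most $(1+\rho)(1-\zeta\eta_0-\delta)$. By the definitions of $c$, $\zeta$ and $\delta$, and by~\eqref{eq:key},
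\[
17c(1-\zeta\eta_0-\delta)=36(1-\mu_0)-19\rho(1+\eta_0)\leq17\rho(1+\eta_0)=\frac{17\rho\mu_1}{1+\rho}\ ,
\]
which completes the proof since $\mu_1/c=1+\chi$.
\end{proof}

Number the outer indices $1,\dots,m$ so that $\eta_1\geq\dots\geq\eta_m$, and set $\eta_{m+1}=\eta'_{m+1}=0$. For $0\leq j\leq m$, we define three vectors. The vectors $L^j$ and $U^j$ equal $h$ on the first $j$ outer indices, and equal $0$ and $1$, respectively, on all other indices. The vector $C^j$ equals $0$ on the first $j$ outer indices and $1$ on all other indices. For a function $\Psi$, let $\langle\Psi\rangle=\eta_0^{-1}\sum_{j=0}^m(\eta_j-\eta_{j+1})\Psi(C^j)$. This is a convex combination, and
\begin{equation}\label{eq:abel}
\sum_{i=1}^m\eta_i[\Psi(C^i)-\Psi(C^{i-1})]=\eta_0[\langle\Psi\rangle-\Psi(\one)]\ .
\end{equation}

\begin{lemma}\label{lem:outer}
It holds that
\begin{align*}
\Phi(o)\leq{}&\Phi(h,o)+\rho[A(L^m)-A(\zero)]+\omega A(U^m)-\rho\eta_0\langle A\rangle-\eta_0A(\one)\\
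&+\iota\,[\chi D(U^m)+\zeta\eta_0\langle D\rangle+\delta D(C^m)-(\chi+\zeta\eta_0+\delta)D(\one)]\ .
\end{align*}
\end{lemma}
\begin{proof}
Denote $\Delta^U_i=A(U^i)-A(U^{i-1})$ and $\Delta^C_i=A(C^i)-A(C^{i-1})$. We move from $o$ to $(h,o)$ in two phases.

In the first phase, we raise every outer coordinate $\ell_i$ from $0$ to $\eta'_i$, reaching a point $o'$. Let $o^j$ be the point that equals $(1,0)$ on the first $j$ outer indices and $(1,1)$ on all other indices. By DR-submodularity, raising $\ell_1,\dots,\ell_j$ from $0$ to $1$ at the point $o$ loses at most $\Phi(o^j)-\Phi(\one)$. Thus, Property~\ref{p:greedy} of Lemma~\ref{lem:basic} and summation by parts give
\[
\Phi(o)-\Phi(o')\leq\sum_{j=1}^m(\eta'_j-\eta'_{j+1})[\Phi(o^j)-\Phi(\one)]\ .
\]
We have $D(o^j)\leq D(C^j)$. To bound $A(o^j)$, we apply Lemma~\ref{lem:step} with $\eta=0$ to the indices $1,\dots,j$, keeping all other indices at $1$. The vectors $q^-$ then go from $C^j$ to $U^j$, and the vectors $q^+$ go from $\one$ to $U^j$. Since $p_i(1-h_i)/h_i=\rho$ and $(1-p_i)h_i/(1-h_i)=\omega_i$, we get
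\[
A(o^j)\leq A(U^j)+\rho[A(U^j)-A(C^j)]+\sum_{i\leq j}\omega_i\Delta^U_i\ .
\]
Combining these bounds,
\begin{equation}\label{eq:phase1}
\Phi(o)-\Phi(o')\leq\sum_{i=1}^m\eta'_i\big[(1+\rho+\omega_i)\Delta^U_i-\rho\Delta^C_i\big]+\iota\sum_{i=1}^m\eta'_i[D(C^i)-D(C^{i-1})]\ .
\end{equation}

In the second phase, we apply Lemma~\ref{lem:step} with $\eta=\eta'_i$ to $i=1,\dots,m$, taking $q^-$ from $L^i$ and $q^+$ from $U^i$. By Lemma~\ref{lem:numbers} and the identity $(1-p_i)/(1-h_i)=\omega_i+1-p_i$,
\begin{equation}\label{eq:phase2}
\Phi(o')-\Phi(h,o)\leq\rho[A(L^m)-A(\zero)]+\sum_{i=1}^m[\omega_i-\eta'_i(\omega_i+1-p_i)]\Delta^U_i+\iota\chi[D(U^m)-D(\one)]\ .
\end{equation}

In the sum of~\eqref{eq:phase1} and~\eqref{eq:phase2}, the terms involving $\Delta^U_i$ and $\Delta^C_i$ add up to
\[
\omega_i\Delta^U_i+\eta'_i\big[(p_i+\rho)\Delta^U_i-\rho\Delta^C_i\big]\ .
\]
By DR-submodularity and concavity, $\Delta^U_i\geq(1-h_i)\Delta^C_i$, so the expression in brackets is non-negative. We may therefore replace $\eta'_i$ here with $\eta_i$, which gives $\omega\Delta^U_i-\rho\eta_i\Delta^C_i$. In the last sum of~\eqref{eq:phase1}, we may replace $\eta'_i$ with $\zeta\eta_i+\delta$ because $D$ is non-increasing. The lemma now follows from~\eqref{eq:abel} and the equality $\omega-\rho\eta_0=\eta_0$.
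\end{proof}

\subsection{Proof of Proposition~\ref{prop:two}}

We average the above bounds over time. Define
\[
Y_1=A_t(h^1)\ ,\qquad Y_0=A_t(h^0)\ ,\qquad Z=A_t(\zero)\ ,\qquad X=\langle A_t\rangle\ ,\qquad X_0=A_t(C^m)\ ,
\]
where $h^1$ and $h^0$ are restricted to the indices that are not small. Then $Y_1(1)=g(h^1,1)$ and $Y_0(1)=g(h^0,1)$. Let $W(t)=(5t+t^2)/6$ and $w=\dot W$. Note that $W(1)=1$, $\int_0^1W=17/36$ and $cW\leq\frac67cw\leq(1-\kappa)w$.

Since $B(o)\leq A(o)+D(\zero)$,
\[
wB(o)\leq cW\cdot B(o)+(w-cW)\cdot A(o)+(w-cW)\cdot D(\zero)\ .
\]
We apply Lemma~\ref{lem:outer} to the first two terms, which leaves us with $cW\cdot B(h,o)+(w-cW)\cdot A(h,o)$. For a weight of $\kappa w$ out of the second of these, we use $A(h,o)\leq A(\zero,o)+A(L^m)-A(\zero)$, followed by Lemma~\ref{lem:middle} with $q=\zero$ and $r=r_0$. For the remaining total weight of $(1-\kappa)w$, we use Lemma~\ref{lem:middle} with $q=h$ and $r=r_1$. The terms involving $A(L^m)$ cancel since $(1-\kappa)r_1=\rho+\kappa$. The terms involving $A(U^m)$ cancel by the definition of $\omega$, and those involving $D(U^m)$ cancel as well. We keep $D(\one)=\hat E-E$, and bound the other values of $D$ by Part~\ref{s:first} of Lemma~\ref{lem:small}. This yields
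\begin{align*}
wB_t(o)\leq{}&w\Big[\mu_1Y_1+\mu_0Y_0-\bar rZ-\rho\eta_0X-\frac\kappa{4r_0}X_0-\eta_0E\Big]+(w-cW)\dot Z\\
&+W\big[\mu_1\dot Y_1+c\zeta\eta_0\dot X+c\delta\dot X_0-\nu(\hat E-E)\big]\ .
\end{align*}
Since $h^0\leq C^m$, we may add $\mu_0W(\dot Y_0-\dot X_0)\geq0$ to the right hand side. Integrating over $[0,1]$, and using Part~\ref{s:hid} of Lemma~\ref{lem:small}, we obtain
\begin{equation}\label{eq:total}
\hid(G)\leq\mu_1Y_1(1)+\mu_0Y_0(1)+\sum_{(f,\gamma,d)}\int_0^1(d\dot f-\gamma wf)+\hat E(0)-\int_0^1(w+\nu W)\hat E+\int_0^1(\nu W-\eta_0w)E\ ,
\end{equation}
where $(f,\gamma,d)$ ranges over the three triples
\[
(Z,\ \bar r,\ w-cW)\ ,\qquad(X,\ \rho\eta_0,\ c\zeta\eta_0W)\ ,\qquad\big(X_0,\ \tfrac\kappa{4r_0},\ (c\delta-\mu_0)W\big)\ .
\]
The next two lemmata show that the terms of~\eqref{eq:total} after the first two have a non-positive total, which proves the proposition.

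\begin{lemma}
The sum over the triples in~\eqref{eq:total} is at most $0.001\int_0^1E$.
\end{lemma}
\begin{proof}
For each triple, let $N(t)=\int_0^t[\gamma(1-W)-d]$. The constants $c$, $\zeta$ and $\delta$ were chosen to make $N(1)=0$ in all three cases. Since $N$ is a cubic polynomial, $N(t)=t(1-t)[(1-t)\dot N(0)-t\dot N(1)]$. For the first triple, $\dot N(0)=\bar r-5/6$ and $-\dot N(1)=7/6-c$ both lie in $[0,0.033]$. For the other two, $\dot N(0)=\gamma$ and $-\dot N(1)=19\gamma/17$, and their values of $\gamma$ add up to less than $0.135$. Thus, the three functions $N$ are non-negative, and their sum is less than $0.047$. Since $f(0)\geq0$, integrating by parts twice gives
\[
\int_0^1(d\dot f-\gamma wf)\leq-\int_0^1\dot N\dot f=\int_0^1N\ddot f\leq\sigma^2\int_0^1NE\ ,
\]
where the last inequality uses Part~\ref{s:second} of Lemma~\ref{lem:small}. It remains to note that $0.047\sigma^2<0.001$.
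\end{proof}

\begin{lemma}
Let $\varphi=w+\nu W$ and $\psi=\nu W-\eta_0w+0.001$. Then $\hat E(0)-\int_0^1\varphi\hat E+\int_0^1\psi E\leq0$.
\end{lemma}
\begin{proof}
Up to rounding in the last digit,
\[
\varphi=0.833333+1.295442t+0.192422t^2\qquad\text{and}\qquad\psi=-0.127741+0.910612t+0.192422t^2\ .
\]
In $[0,1]$, the function $\psi$ changes sign only at $t\approx0.13635$, and $(1-\sigma)\varphi-\psi$ is positive. Let $z=0.775$ and $\psi^+=\max\{\psi,0\}$. Direct integration gives
\[
\int_0^z\varphi e^{-\sigma t}dt>1.0004\ ,\qquad\int_0^z\psi^+e^{-\sigma t}dt<0.1968\ ,\qquad\int_z^1[(1-\sigma)\varphi-\psi]e^{-\sigma t}dt>0.1978\ .
\]
We use the first inequality in Part~\ref{s:top} of Lemma~\ref{lem:small} for $t\leq z$, which cancels $\hat E(0)$, and the second one for $t>z$. The expression in the lemma is then at most
\[
\int_0^z\psi^+E-\int_z^1[(1-\sigma)\varphi-\psi]E\leq e^{\sigma z}E(z)\cdot(0.1968-0.1978)\leq0\ ,
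\]
since $e^{\sigma t}E(t)$ is non-decreasing by Part~\ref{s:second} of Lemma~\ref{lem:small}.
\end{proof}

\section{Matching Inapproximability}\label{sec:hard}

In this section, we prove Theorem~\ref{thm:hard}. A template conceals the optimal solution only to first order, and we need a function that conceals it exactly. Let $\bar q_i=p_iu_i+(1-p_i)\ell_i$.

\begin{lemma}\label{lem:flat}
For every $\eta>0$, there are a rational $p\in(0,1)^k$, constants $R,d_0>0$, a function $H$, and a bounded non-negative DR-submodular function $\hat G(u,\ell,a,s)$ with a locally Lipschitz gradient, such that
\begin{enumerate}
\item $\hat G(\one,\zero,1,0)\geq1$.
\item $\hat G=H(\bar q,a+s)$ whenever $\|u-\ell\|_2<d_0$ and either $a<d_0$ or $s>4R$.
\item $H(q,s)\leq\alpha^*+8\eta$ for all $q\leq p$ and $s\leq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $z=(u,\ell)$. Take a template whose ratio is close to $\alpha^*$, and apply Lemma~\ref{lem:smooth} to it twice with a small $\gamma$. After scaling, we have a template $G=A(z,s)+a\psi(z,s)$ with $\hid(G)=1$ and $\vis(G)\leq\alpha^*+\eta$. We claim that
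\begin{enumerate}
\item[(i)] $A$, $\psi$ and $\partial_sA$ have locally Lipschitz gradients,
\item[(ii)] $\psi$ and $\nabla\psi$ are bounded, and $\partial_s\psi\to0$ uniformly in $z$ as $s\to\infty$.
\end{enumerate}
Indeed, the slope $\psi$ of any template is non-negative and non-increasing, and hence bounded. After one application of Lemma~\ref{lem:smooth}, its derivative in the all ones direction is bounded. Its partial derivatives all have the same sign, so they are bounded too. In particular, $\psi(\cdot,s)$ converges uniformly as $s\to\infty$. In the second application, a derivative in $s$ can be moved onto the density of $\xi_0$, whose derivative has integral zero. This gives the claims about $\partial_sA$ and $\partial_s\psi$.

Next, add $\eta s$ to $A$. Now $\vis(G)\leq\alpha^*+2\eta$, and $\partial_sA-\psi\geq\eta$ on the diagonal. Let $\vartheta$ be a smooth non-increasing function that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. We modify $G$ in three steps, each of which may create small positive entries in the Hessian, and then remove these entries in a fourth step.

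\emph{Step 1: removing the dependence on $a$ and $s$ for large $s$.} For a large $R\geq1$, let $\phi(s)=\int_0^s\vartheta(r/R)dr$ and
\[
G_1(z,a,s)=G(z,a\phi'(s),\phi(s))\ .
\]
For $s\geq2R$, this function depends only on $z$. The $(z,z)$ entries of its Hessian are non-positive. Since $G$ is DR-submodular, $\partial_sG\geq0$ and $\phi''\leq0$, we also have
\[
\partial_z\partial_sG_1\leq a\phi''\partial_z\psi=O(1/R)\qquad\text{and}\qquad\partial_s^2G_1\leq2a\phi'\phi''\partial_s\psi+a\phi'''\psi=o(1/R)\ .
\]
The estimates use (ii) and the fact that $\phi''(s)\neq0$ only when $\phi(s)\geq R$.

\emph{Step 2: making the last condition of~\eqref{eq:calib} an equality.} Let $\lambda\colon\mathbb R\to\nnR$ be smooth, with $0\leq\lambda'\leq1$ and $\lambda(r)=r$ for $r\geq\eta$. Let $\Lambda=\lambda(\partial_sA-\psi)$. For a small $\delta>0$, define
\[
G_2=G_1+\delta(1-e^{-a/\delta})\cdot\phi'(s)\cdot\Lambda(z,\phi(s))\ .
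\]
Then $\partial_aG_2=\phi'\cdot[(1-e^{-a/\delta})\psi+e^{-a/\delta}(\psi+\Lambda)]$. The sum $\psi+\Lambda$ is a non-decreasing function of $\psi$ and $\partial_sA$, so it is non-increasing in $z$ and $s$. Since $\psi,\Lambda\geq0$, it follows that $\partial_aG_2$ is non-increasing in all variables. By (i), the other entries of the Hessian change by $O(\delta)$ for fixed $R$, and only for $s\leq2R$. On the diagonal, we now have $\partial_aG_2=\phi'\partial_sA=\partial_sG_2$.

\emph{Step 3: flattening.} The function $\bar G=g(\bar q,\phi(a+s))$ is DR-submodular. By~\eqref{eq:calib} and Step~2, the difference $\Delta=G_2-\bar G$ vanishes on the diagonal together with its gradient. For $s\geq2R$, it depends only on $z$. Let
\[
d=\big(\|u-\ell\|_2^2+a^2\vartheta(s/(2R))^2\big)^{1/2}\ .
\]
Since $\nabla\Delta$ is Lipschitz, $|\Delta|=O(d^2)$ and $\|\nabla\Delta\|=O(d)$ everywhere. For a small $\gamma'>0$, let $\Theta=\vartheta(\gamma'\ln(1/d))$ and $G_3=\bar G+\Theta\Delta$. Then $\Theta=1$ for $d\geq1$, and $\Theta=0$ for $d\leq e^{-2/\gamma'}$. Moreover, $\|\nabla\Theta\|=O(\gamma'/d)$ and $\|\nabla^2\Theta\|=O(\gamma'/d^2)$. Hence, for fixed $R$ and $\delta$,
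\[
\nabla^2G_3=\Theta\nabla^2G_2+(1-\Theta)\nabla^2\bar G+O(\gamma')\ .
\]
The function $G_3$ is non-negative, and it depends only on $z$ for $s\geq4R$.

\emph{Step 4: restoring DR-submodularity.} Let $\mu=\frac1k\sum_i\bar q_i$ and
\[
J=(3-\mu-\mu^2)\cdot\big(1+R(1-e^{-(a+s)/R})\big)\ .
\]
All entries of the Hessian of $J$ are non-positive. Moreover, there is a constant $c'>0$, depending only on $p$, such that the $(z,z)$ entries are at most $-c'$ everywhere, and for $s\leq4R$, the $(z,a)$ and $(z,s)$ entries are at most $-c'$ and the remaining entries are at most $-c'/R$. We choose $R$ large enough, then $\delta$ small enough, and then $\gamma'$ small enough. By the above estimates, this makes $\hat G=G_3+\eta J$ DR-submodular.

At $(\one,\zero,1,0)$ we have $\hat G\geq G_2\geq G=1$. The second property holds with $d_0=e^{-2/\gamma'}/2$ and $H=\bar G+\eta J$, which is a function of $\bar q$ and $a+s$. The third property holds since $J\leq6$ when $a+s\leq1$.
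\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Apply Lemma~\ref{lem:flat} with $\eta=\eps/10$, and fix an integer $K>2(4R+1)/d_0$. Let $m$ be a large integer such that every $p_im$ is integral. The ground set consists of a part $\cN_0$ of size $Km$ and parts $\cN_1,\dots,\cN_k$ of size $m$. The partition matroid allows $m$ elements from $\cN_0$ and $p_im$ elements from $\cN_i$. Let $O$ be a uniformly random base of this matroid.

Given $y\in[0,1]^\cN$, let $u_i$ and $\ell_i$ be the averages of $y$ over $\cN_i\cap O$ and $\cN_i\setminus O$. Let $a$ and $s$ be the sums of $y$ over $\cN_0\cap O$ and $\cN_0\setminus O$, divided by $m$. Define $F_O(y)=\hat G(u,\ell,a,s)$. This function is non-negative, smooth and DR-submodular, so its restriction to $\{0,1\}^\cN$ is a submodular set function. Its value at $O$ is at least $1$. In contrast, the function $\bar F(y)=H(\bar q,a+s)$ does not depend on $O$, and it is at most $\alpha^*+8\eta$ on the matroid polytope.

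Fix a vector $y$, which also fixes $a+s$. If $a+s>4R+1$, then $s>4R$. Otherwise, $\mathbb E[a]=(a+s)/K<d_0/2$. Thus, by Hoeffding's inequality for sampling without replacement, the condition in the second property of Lemma~\ref{lem:flat} holds with probability $1-e^{-\Omega(m)}$. This condition is open, so when it holds, $F_O$ and $\bar F$ have the same value and gradient at $y$.

Now fix the random bits of an algorithm making $M$ queries, and run it on $\bar F$. Its queries and output do not depend on $O$. With probability at least $1-(M+1)e^{-\Omega(m)}$, the condition holds at all of these points. In that case, the algorithm behaves identically on $F_O$, and its output has value at most $\alpha^*+8\eta$. Since $\hat G$ is bounded and $|\cN|=O(m)$, an expected value of $\alpha^*+\eps$ requires $M=2^{\Omega(|\cN|)}$.
\end{proof}

\section{Concluding Remarks}

We have shown that one constant $\alpha^*$ is the approximability threshold both for submodular maximization over a matroid and for DR-submodular maximization over a down-closed body, and that it exceeds $2\sqrt3-3$. Finding its value is now a question about templates alone. A template with a small ratio gives an inapproximability result, and an inequality valid for all templates gives a better guarantee for Algorithm~\ref{alg:main}.

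We do not expect Theorem~\ref{thm:bound} to be tight, as its second candidate receives less than half a percent of the weight. The obstacle to increasing this weight in our proof is that it also increases $\sigma$. It would be interesting to know whether $\alpha^*=\beta_*$, and whether a single cardinality constraint has the same threshold as a general matroid.

\end{document}
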